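\documentclass[aos,preprint]{imsart}
\RequirePackage{amsmath,amsfonts,amsthm}
\RequirePackage[authoryear]{natbib}
\RequirePackage[colorlinks,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\startlocaldefs
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Red}{\operatorname{Red}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\endlocaldefs

\begin{document}
\begin{frontmatter}
\title{Minimax Optimality of Maximum Likelihood on Convex Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
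\runtitle{Maximum Likelihood on Convex Models}

\begin{abstract}
For every pointwise separable convex class of densities, we bound the
squared Hellinger risk of the maximum likelihood estimator by
$C_\beta\sup_{m\geq n}(m/n)^\beta R_m$. Here $R_m$ is the minimax risk
with $m$ observations, $\beta>2/3$ is arbitrary, and $C_\beta$ depends
only on $\beta$. Maximum likelihood therefore attains the minimax rate,
with no logarithmic loss, whenever that rate is $n^{-b}L(n)$ with $b>2/3$
and $L$ slowly varying. This applies to the nonparametric maximum
likelihood estimator in mixture models with general kernels and in any
dimension. The exponent $2/3$ is sharp: on a convex class of bounded
densities with minimax rate $n^{-2/3}$, maximum likelihood can be
inconsistent.

The proof uses no brackets. Its main step bounds the supremum of a complex
polynomial over a convex set by an average over a neighborhood of the set.
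The cost depends only on metric entropy, and not on the degree or the
dimension. We obtain this bound by chaining with the Brunn--Minkowski
inequality. It gives a likelihood ratio inequality under local Hellinger
metric entropy, a risk bound under misspecification, the rate $M/n$ for
mixtures of $M$ arbitrary densities, and a comparison of worst-case regret
with minimax redundancy.
\end{abstract}

\begin{keyword}[class=MSC]
\kwdgroup[type=primary]{\kwd{62G07}}
\kwdgroup[type=secondary]{\kwd{62C20}\kwd{52A40}}
\end{keyword}
\begin{keyword}
\kwd{convex models}
\kwd{nonparametric maximum likelihood}
\kwd{minimax risk}
\kwd{Hellinger distance}
\kwd{metric entropy}
\end{keyword}
\end{frontmatter}

\section{Introduction}\label{sec:intro}
Let $\mu$ be a $\sigma$-finite measure on a space $\mathcal X$. A density
is an everywhere defined measurable function $f:\mathcal X\to[0,\infty)$
with $\int f\,d\mu=1$. Our loss is $H^2(f,g)=\int(\sqrt f-\sqrt g)^2d\mu$.
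A \emph{convex model} is a nonempty convex set $\cF$ of densities that has
a countable subset $\cF_0$ such that each member of $\cF$ is the pointwise
limit of a sequence in $\cF_0$. Some separability condition is needed,
because the likelihood depends on the versions of the densities
\citep[Proposition~1]{BB2018}. The main examples are the mixture models
\begin{equation}\label{eq:mixture}
 \cF=\Bigl\{\int_\Theta k_\theta\,dG(\theta):
 G\text{ is a probability measure on }\Theta\Bigr\},
\end{equation}
where $\Theta$ is a separable metric space, each $k_\theta$ is a density,
and $\theta\mapsto k_\theta(x)$ is bounded and continuous for every $x$.
The mixing law may also be restricted to any convex set.

A maximum likelihood estimator (MLE) is any
\begin{equation}\label{eq:mle}
 \widehat f_n\in\operatorname*{arg\,max}_{f\in\cF}\prod_{i=1}^nf(X_i).
\end{equation}
Observations at which every member of $\cF$ vanishes are left out of the
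product; they occur only under misspecification. Statements about the risk
refer to an arbitrary measurable maximizer, when one exists. For
\eqref{eq:mixture}, this is the nonparametric maximum likelihood estimator
(NPMLE). The minimax risk of a set $\cB$ of densities is
\[
 R_n(\cB)=\inf_{\widetilde f_n}\sup_{f\in\cB}
 \E_{f^{\otimes n}}H^2(\widetilde f_n,f),
\]
where $\widetilde f_n$ ranges over all density estimators.

The NPMLE was only recently shown to attain the order of $R_n$ for Gaussian
location mixtures with sub-Gaussian mixing laws. \citet{HM2026} proved this
on the line, and \citet[Corollary~1.2]{WL2026} proved it in each fixed
dimension. Both proofs construct sharp local brackets and use the form of
the Gaussian kernel.

Behind these results is an older question. Estimators built from tests
achieve the rate given by the Hellinger metric entropy of the model
\citep{LeCam1973,Birge1983}. The general bounds for the MLE require
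bracketing entropy \citep{BM1993,WS1995}, which can be much larger.
\citet[Section~5.1]{BFR2023} list this gap as an open problem. Without
convexity, the MLE can be inconsistent even on very small models
\citep{Bahadur1958,Birge2006}. We show that convexity alone closes the gap
at polynomial rates faster than $n^{-2/3}$, and that it fails to do so at
$n^{-2/3}$.

\begin{theorem}\label{thm:main}
For each $\beta>2/3$ there is a constant $C_\beta<\infty$, depending only
on $\beta$, such that for every convex model $\cF$, every $n\geq1$, and
every MLE $\widehat f_n$,
\begin{equation}\label{eq:main}
 \sup_{f\in\cF}\E_{f^{\otimes n}}H^2(\widehat f_n,f)
 \leq C_\beta\sup_{m\geq n}\Bigl(\frac mn\Bigr)^{\beta}R_m(\cF).
\end{equation}
\end{theorem}

Suppose that some estimator has maximal risk $O(n^{-b}L(n))$, where $b>2/3$
and $L$ is slowly varying. Taking $2/3<\beta<b$ shows that the MLE also has
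maximal risk $O(n^{-b}L(n))$. If we know only that $R_n(\cF)=O(n^{-b})$,
then the supremum in \eqref{eq:main} is attained at $m=n$ for infinitely
many $n$. For those $n$, the MLE is minimax up to the factor $C_\beta$.

\begin{theorem}\label{thm:sharp}
There is a convex model $\cF$ of Lebesgue densities on $[0,1)$, with values
in $[5/8,11/8]$ and containing the uniform density $f_0$, such that
$R_n(\cF)\asymp n^{-2/3}$ and the following holds. For every $n\geq1$,
almost surely under $f_0^{\otimes n}$, an MLE exists and every MLE
satisfies $H(\widehat f_n,f_0)\geq1/16$.
\end{theorem}

Theorem~\ref{thm:main} follows from a local bound, which also allows
misspecified models and observations with different laws. Write
\[
 B_\cF(f_0,\delta)=\{f\in\cF:H(f,f_0)\leq\delta\}.
\]
This set is convex, because $H^2$ is convex in each argument. Let
$N(u,\cB,H)$ be the least number of Hellinger balls of radius $u$ that
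cover $\cB$. Let $\dim(\varepsilon,\cB)$ be the least dimension of a linear
subspace of $L^1(\mu)$ that is within $L^1$ distance $\varepsilon$ of every
member of $\cB$.

\begin{theorem}\label{thm:local}
Let $\cF$ be a convex model, $f_0\in\cF$, $n\delta^2\geq1$, and
$\cB=B_\cF(f_0,\delta)$. Assume one of the following.
\begin{enumerate}
\item[(a)] For some $\beta>2/3$, we have
$R_m(\cB)\leq\delta^2(n/m)^\beta$ for all $m\geq n$.
\item[(b)] $\displaystyle\int_0^\delta
\sqrt{(\delta/u)\log N(u,\cB,H)}\,du\leq\sqrt n\,\delta^2$.
\item[(c)] For some $0\leq\alpha<1$, we have
$\dim(s\delta^2,\cB)\leq n\delta^2s^{-\alpha}$ for all $0<s\leq1$.
\end{enumerate}
Let $X_1,\ldots,X_n$ be independent with arbitrary densities
$p_1,\ldots,p_n$, and set $p=n^{-1}\sum_ip_i$. For each $t\geq0$, with
probability at least $1-e^{-t}$, every MLE satisfies
\begin{equation}\label{eq:oracle}
 H^2(\widehat f_n,p)\leq C\bigl\{H^2(p,f_0)+\delta^2+t/n\bigr\},
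\end{equation}
and every $f\in\cF$ satisfies
\begin{equation}\label{eq:lr}
 \sum_{i=1}^n\log\frac{f(X_i)}{p(X_i)}
 \leq-cnH^2(f,p)+C\bigl\{nH^2(p,f_0)+n\delta^2+t\bigr\}.
\end{equation}
The constant $c>0$ is universal. The constant $C$ depends only on $\beta$
in case~(a), is universal in case~(b), and depends only on $\alpha$ in
case~(c).
\end{theorem}

Case~(a) shows that the MLE adapts to the difficulty of the model near the
truth. Case~(b) is the condition of \citet{WS1995} with the brackets removed
and the weight $\delta/u$ inserted. It gives the rate $n^{-2/(2+\alpha)}$
when $\log N(u,\cF,H)=O(u^{-\alpha})$ with $\alpha<1$. The model in
Theorem~\ref{thm:sharp} satisfies this entropy bound with $\alpha=1$. When
$p\in\cF$, inequality \eqref{eq:lr} also covers approximate maximizers.
Case~(c) reduces the analysis of an NPMLE to linear approximation of its
kernel in $L^1$.

\begin{corollary}\label{cor:examples}
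The following bounds hold, with a universal constant $C$.
\begin{enumerate}
\item[(i)] Let $\cF$ be a convex set of densities in a linear space of
functions of dimension $M$. With $X_i$ and $p$ as in
Theorem~\ref{thm:local}, and with probability at least $1-e^{-t}$,
\[
 H^2(\widehat f_n,p)\leq C\Bigl\{\inf_{f\in\cF}H^2(p,f)+\frac{M+t}n\Bigr\}.
\]
If $p\in\cF$, the maximal log likelihood ratio against $p$ is at most
$C(M+t)$ on the same event.
\item[(ii)] In \eqref{eq:mixture}, let $\Theta\subset\R^d$ be compact.
Suppose that $\theta\mapsto k_\theta$ extends to a holomorphic map from a
complex neighborhood of $\Theta$ into $L^1(\mu;\C)$. For $n\geq2$, the
maximal risk of the NPMLE over $\cF$ is at most
$C_{k,\Theta}(\log n)^d/n$. For each $d$, there is such a kernel with
$R_n(\cF)\asymp(\log n)^d/n$.
\item[(iii)] In \eqref{eq:mixture}, let $k_\theta$ be the $N(\theta,I_d)$
density and let $\Theta\subseteq\{\norm\theta_2\leq r\}$. For all $d$, $r$,
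and $n$, the maximal risk of the NPMLE over $\cF$ is at most
$C\binom{q+d}d/n$, where $q=\lceil6(d+r^2+\log n)\rceil$.
\end{enumerate}
\end{corollary}

Part~(ii) includes Student kernels, exponential families with $\Theta$ in
the interior of the natural parameter space, and mixtures of logistic
regressions with bounded covariates. Part~(iii) contains
\citet[Theorem~4.1]{WL2026}, and we recover their Theorem~1.1 in
Section~\ref{sec:applications}.

The method also applies to prediction under logarithmic loss. Define the
minimax redundancy and the worst-case regret \citep{Shtarkov1987} by
\[
 \Red_n(\cF)=\inf_{Q}\sup_{f\in\cF}\mathrm{KL}(f^{\otimes n}\Vert Q),
 \qquad
 \Reg_n(\cF)=\log\int\sup_{f\in\cF}f^{\otimes n}\,d\mu^{\otimes n},
\]
where $Q$ ranges over densities on $\mathcal X^n$. One always has
$\Red_n\leq\Reg_n$.

\begin{corollary}\label{cor:regret}
For each $0<\gamma<1/3$ there is a constant $C_\gamma$ such that, for every
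convex model $\cF$ and every $n\geq1$,
\[
 \Reg_n(\cF)\leq C_\gamma\Bigl\{1+\sup_{m\geq n}(n/m)^\gamma\Red_m(\cF)\Bigr\}.
\]
The model in Theorem~\ref{thm:sharp} has $\Red_n=O(n^{1/3})$ and
$\Reg_n\geq n\log(9/8)$, so the bound fails at $\gamma=1/3$.
\end{corollary}

\subsection{Proof strategy and relation to earlier work}
Bracketing integrals cannot give these results, even in finite dimension.
Consider the densities $1+\langle\theta,x\rangle$, $\norm\theta_2\leq1$,
with respect to the uniform law on the unit sphere of $\R^M$. For
$\delta\leq M^{-1/2}$, the Hellinger ball of radius $\delta$ about $1$
contains all parameters with $\norm\theta_2\leq\delta\sqrt M$. The
parameters in one bracket of Hellinger width $\delta$ form a set of mean
width at most $2\sqrt2\,\delta$. By Urysohn's inequality, this set has no
more volume than a Euclidean ball of radius $\sqrt2\,\delta$. So at least
$(M/2)^{M/2}$ brackets are needed, and a factor $\log M$ is lost.

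We use instead the fact that $\prod_if(X_i)$ is a polynomial in $f$. Allow
$f$ to take complex values, and let $A$ be a convex body of complex
perturbations that is invariant under multiplication by $e^{i\theta}$. The
likelihood at $f$ is at most the average of its modulus over $f+A$. Its
supremum over a set $B$ is therefore at most $\Vol(A+B)/\Vol(A)$ times its
average over $A+B$. The expectation of this average can be bounded by
Fubini's theorem and independence.

The main task is to find a small body $A$ whose volume grows little when
$B$ is added, with no dependence on the dimension. In
Section~\ref{sec:poly} we take a weighted Minkowski sum with one summand for
each scale. Its log volume is a concave function of the weights. Covering
numbers bound the differences between consecutive partial derivatives, and
these differences telescope.

Section~\ref{sec:likelihood} applies this to likelihoods. In particular, it
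bounds a local Shtarkov integral by entropy, with a coefficient that can be
made small by enlarging $A$. Conversely, the existence of a good estimator
bounds entropy by a local Shtarkov integral. In Section~\ref{sec:risk} we
combine the two inequalities and absorb the entropy term. Only the minimax
risk remains.

For Gaussian mixtures, bounds with extra logarithmic factors go back to
\citet{GV2001}, \citet{Zhang2009}, and \citet{SG2020}. For compactly
supported mixing laws on the line, \citet[Theorem~18]{CW2026} obtain the
optimal rate $\log n/(n\log\log n)$ with an estimator built from tests.
\citet{HM2026} then prove it for the constrained NPMLE.
Theorem~\ref{thm:main} derives the second of these results from the first.

Convexity has long been used in the analysis of the MLE
\citep{vdG1993,vdG1996,Patilea2001}, together with bracketing or empirical
entropy conditions. \citet[Section~6]{BB2018} show that the MLE on a convex
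model is a $\rho$-estimator, and hence robust to Hellinger misspecification.
The form of \eqref{eq:oracle} comes from their work. For mixtures of $M$
arbitrary densities, their VC bounds have an extra logarithm.
\citet[Section~3]{CLMQZ2026} remove it for the Birg\'e--Le Cam tournament by
bounding the local metric entropy. Corollary~\ref{cor:examples}(i) removes
it for the MLE. Lower bounds on the minimax risk in terms of entropy are
well known when Kullback--Leibler divergence and squared Hellinger distance
are comparable \citep{YB1999,SN2022,JPW2023}. We do not assume this.

Comparing a maximal likelihood with an integrated one through a volume ratio
is the basis of universal portfolio bounds \citep{Cover1991,BK1999}, where
it costs $\log n$ per dimension. Passing between covering numbers and
volumes of Minkowski sums is standard in convex geometry
\citep[Chapter~7]{Pisier1989}. We use midpoint densities as in
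\citet{BM1993}. \citet{GM2019} relate Shtarkov integrals to estimation risk.
Earlier entropy bounds on these integrals use pointwise or sequential covers
\citep{CBL2001,JPR2025}, or concern the Gaussian sequence model
\citep{Mourtada2023}.

\section{Polynomial suprema via convex geometry}\label{sec:poly}

For a nonempty subset $B$ of a seminormed space and an integer $l\geq0$, let
$N_l(B)$ be the least number of sets of diameter at most $2^{-l}$ that cover
$B$. Define
\begin{equation}\label{eq:gamma}
 \Gamma(B)=\sum_{l=0}^\infty2^{-l/2}\sqrt{1+\log N_l(B)}.
\end{equation}
This quantity is translation invariant and increasing in $B$. It is finite
when $B$ is a compact subset of a finite-dimensional space.

In this section, $E$ is a finite-dimensional complex vector space with a
seminorm, and $U$ is its closed unit ball. A polynomial on $E$ means a
holomorphic polynomial.

\begin{theorem}[Polynomial suprema]\label{thm:poly}
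Let $B$ be a compact convex set with $0\in B\subseteq U$. Let
$\lambda,s>0$, and let $S$ be a nonempty compact subset of $sB$. There is a
compactly supported probability measure $\pi$ on $S+\lambda U$ such that
\begin{equation}\label{eq:poly}
 \sup_{z\in S}|P(z)|^\tau
 \leq\exp\Bigl\{\frac{32\,s\,\Gamma(B)^2}{\lambda}\Bigr\}
 \int|P|^\tau\,d\pi
\end{equation}
for every polynomial $P$ on $E$ and every $\tau>0$.
\end{theorem}

The case $B=\{0\}$ is trivial. Otherwise we replace $E$ by the complex span
of $B$. Let $k$ be the real dimension of $E$, and let $\Vol$ be Lebesgue
measure on $E$. Call a set \emph{circled} if it is invariant under
multiplication by $e^{i\theta}$ for every real $\theta$. A convex body is a
compact convex set with nonempty interior.

We use two classical facts \citep[Sections~5.1 and~7.1]{Schneider2014}. The
Brunn--Minkowski inequality states that, for nonempty compact sets
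$A_0,A_1$ and $0<\theta<1$,
\[
 \Vol\bigl((1-\theta)A_0+\theta A_1\bigr)
 \geq\Vol(A_0)^{1-\theta}\Vol(A_1)^\theta.
\]
Minkowski's theorem states that, for convex bodies $W_0,\ldots,W_L$, the
function $t\mapsto\Vol(\sum_lt_lW_l)$ on $[0,\infty)^{L+1}$ is a homogeneous
polynomial of degree $k$ with nonnegative coefficients.

\subsection{Exchanging one scale for the next}
Set $D=B-B$ and
\[
 K=\bigcap_{\theta\in\R}e^{i\theta}(D+iD),
 \qquad W_l=K\cap2^{2-l}U\quad(l\geq0).
\]
The set $K$ is compact, convex, and circled. Since $D$ is convex and
symmetric, $e^{-i\theta}x=x\cos\theta-ix\sin\theta$ lies in $D+iD$ for every
$x\in D$. Hence
\[
 B\subseteq D\subseteq K\subseteq D+iD\subseteq4U.
\]
In particular, $K$ spans $E$ over $\R$, so $0$ is an interior point of $K$.
Each $W_l$ is therefore a circled convex body, and $W_0=K$.

\begin{lemma}[Exchange of scales]\label{lem:exchange}
Let $A'$ be a nonempty compact convex set with $A'=-A'$. For all $t>0$ and
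$l\geq0$,
\[
 \Vol(A'+tW_l)\leq N_l(B)^4\,\Vol(A'+tW_{l+1}).
\]
\end{lemma}

\begin{proof}
Since $K\subseteq B-B+iB-iB$, we can write $K$ as a union of at most
$N_l(B)^4$ nonempty sets $T$ of diameter at most $2^{2-l}$. After taking
closures, we may assume that they are compact. For each of them,
$\frac12(T-T)$ lies in $K$ by symmetry and convexity, and it lies in
$2^{1-l}U$ by the diameter bound. So $\frac12(T-T)\subseteq W_{l+1}$.

The set $A'-tT$ is the reflection of $A'+tT$, and the two have the same
volume. The Brunn--Minkowski inequality gives
\[
 \Vol(A'+tT)
 \leq\Vol\bigl(\tfrac12(A'+tT)+\tfrac12(A'-tT)\bigr)
 \leq\Vol(A'+tW_{l+1}).
\]
The sets $A'+tT$ cover $A'+tW_l$. Summing over $T$ proves the lemma.
\end{proof}

\subsection{Chaining the derivatives of the volume}

\begin{lemma}[A body with slow volume growth]\label{lem:body}
For each $\lambda>0$, there is a circled convex body $A\subseteq\lambda U$
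such that
\[
 \Vol(A+sB)\leq\exp\{32\,s\,\Gamma(B)^2/\lambda\}\Vol(A)
 \qquad\text{for all }s\geq0.
\]
\end{lemma}

\begin{proof}
Write $\Gamma=\Gamma(B)$, and set
\[
 \gamma_l=\sqrt{1+\log N_l(B)},\qquad
 t_l=\frac{\lambda\,2^{l/2}\gamma_l}{4\Gamma}.
\]
Since $t_l\to\infty$, we can fix $L\geq1$ with
$k/t_L\leq16\Gamma^2/\lambda$. Let $A=\sum_{l=0}^Lt_lW_l$. This is a circled
convex body. It lies in $\lambda U$ because
$\sum_{l\geq0}t_l2^{2-l}=\lambda$.

For nonzero $y\in[0,\infty)^{L+1}$, define
$\Lambda(y)=\log\Vol(\sum_{l=0}^Ly_lW_l)$. The $W_l$ are convex, so the
Brunn--Minkowski inequality shows that $\Lambda$ is concave. Let
$t=(t_0,\ldots,t_L)$. By Minkowski's theorem, $\Lambda$ has a gradient
$g=(g_0,\ldots,g_L)$ at $t$, with $g_l\geq0$ and $\sum_lt_lg_l=k$. Thus
\begin{equation}\label{eq:last-derivative}
 g_L\leq k/t_L\leq16\Gamma^2/\lambda.
\end{equation}

Let $e_0,\ldots,e_L$ be the coordinate vectors and fix $l<L$. Apply
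Lemma~\ref{lem:exchange} with $A'=\sum_{j\neq l}t_jW_j$, and then use
concavity:
\begin{align*}
 \Lambda(t)
 &\leq4\gamma_l^2+\Lambda(t-t_le_l+t_le_{l+1})\\
 &\leq4\gamma_l^2+\Lambda(t)-t_l(g_l-g_{l+1}).
\end{align*}
It follows that
\[
 g_l-g_{l+1}\leq\frac{4\gamma_l^2}{t_l}
 =\frac{16\Gamma}\lambda\,2^{-l/2}\gamma_l.
\]
Summing over $l<L$ and adding \eqref{eq:last-derivative} gives
$g_0\leq32\Gamma^2/\lambda$. Since $B\subseteq W_0$, concavity now yields
\[
 \log\Vol(A+sB)\leq\Lambda(t+se_0)\leq\log\Vol(A)+sg_0.\qedhere
\]
\end{proof}

\subsection{Construction of the measure}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Take $A$ from Lemma~\ref{lem:body}, and let $\pi$ be the uniform law on the
compact set $S+A$. For $z,w\in E$, the function
$\zeta\mapsto|P(z+\zeta w)|^\tau$ is subharmonic on $\C$. So
\[
 |P(z)|^\tau\leq\frac1{2\pi}\int_0^{2\pi}|P(z+e^{i\theta}w)|^\tau\,d\theta.
\]
Average over $w\in A$. Multiplication by $e^{i\theta}$ preserves both $A$
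and Lebesgue measure. For $z\in S$, we obtain
\[
 |P(z)|^\tau\leq\frac1{\Vol(A)}\int_{z+A}|P(y)|^\tau\,dy
 \leq\frac{\Vol(S+A)}{\Vol(A)}\int|P|^\tau\,d\pi.
\]
Since $S\subseteq sB$, Lemma~\ref{lem:body} bounds the volume ratio.
\end{proof}

\section{Likelihood bounds for convex models}\label{sec:likelihood}

Fix a density $f_0$ and $\delta>0$. For an integrable function
$w:\mathcal X\to\C$, define the seminorm
\begin{equation}\label{eq:norm}
 \norm w_{f_0,\delta}=\inf\bigl\{\lambda>0:\
 w=a\sqrt{f_0}+b,\ \norm a_2\leq2\lambda\delta,\
 \norm b_1\leq2\lambda\delta^2\bigr\}.
\end{equation}
Here $a$ and $b$ are complex functions, and $\norm\cdot_1$ and
$\norm\cdot_2$ are taken with respect to $\mu$. The next lemma shows that
this seminorm is controlled by the Hellinger distance near $f_0$. It also
shows that a small complex perturbation of a density behaves like a nearby
density.

\begin{lemma}[Complex perturbations]\label{lem:perturb}
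We have $\norm w_{f_0,\delta}\leq\norm w_1/(2\delta^2)$. If $f$ and $f'$ are
densities within Hellinger distance $\delta$ of $f_0$, then
\begin{equation}\label{eq:norm-hellinger}
 \norm{f-f'}_{f_0,\delta}\leq H(f,f')/\delta.
\end{equation}
Next, let $g$ and $p$ be any densities. Suppose that $\int w\,d\mu=0$ and
$\norm w_{f_0,\delta}\leq\lambda$, where $\lambda\geq1$. Set
$\eta=6\lambda^2\delta^2+2\lambda\delta H(g,f_0)$. Then
\begin{align}
 \int|g+w|\,d\mu&\leq1+2\eta,\label{eq:mass}\\
 \int\sqrt{p\,|g+w|}\,d\mu&\leq1+2\eta-\tfrac14H^2(g,p).\label{eq:affinity}
\end{align}
\end{lemma}

\begin{proof}
Taking $a=0$ gives the first claim. For \eqref{eq:norm-hellinger}, write
\[
 f-f'=2(\sqrt f-\sqrt{f'})\sqrt{f_0}
 +(\sqrt f-\sqrt{f'})(\sqrt f+\sqrt{f'}-2\sqrt{f_0}).
\]
By Cauchy--Schwarz, the last term has $L^1$ norm at most $2\delta H(f,f')$.

The remaining bounds are continuous in $\lambda$. We may therefore assume
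that $w$ has a decomposition as in \eqref{eq:norm} at the given $\lambda$.
Then $w=a\sqrt g+b'$ with $b'=b+a(\sqrt{f_0}-\sqrt g)$, and
\[
 \norm a_2^2+\norm{b'}_1
 \leq4\lambda^2\delta^2+2\lambda\delta^2+2\lambda\delta H(g,f_0)\leq\eta.
\]
Pointwise,
\[
 |g+a\sqrt g|\leq\tfrac12\bigl(g+|\sqrt g+a|^2\bigr)
 =g+\sqrt g\operatorname{Re}a+\tfrac12|a|^2.
\]
Since $\int a\sqrt g\,d\mu=-\int b'\,d\mu$, we get
$\int|g+w|\,d\mu\leq1+\frac12\norm a_2^2+2\norm{b'}_1$. This proves
\eqref{eq:mass}.

Set $\xi=\sqrt{|g+w|}$ and $\xi'=\sqrt{|g+a\sqrt g|}$. Then
$|\xi-\xi'|\leq\sqrt{|b'|}$. Also $|\xi'-\sqrt g|\leq|a|$, because
$|(\xi')^2-g|\leq|a|\sqrt g$. Hence $\norm{\xi-\sqrt g}_2^2\leq2\eta$, and
the triangle inequality gives
$\norm{\xi-\sqrt p}_2^2\geq\frac12H^2(g,p)-2\eta$. By \eqref{eq:mass},
\[
 2\int\xi\sqrt p\,d\mu=1+\norm\xi_2^2-\norm{\xi-\sqrt p}_2^2
 \leq2+4\eta-\tfrac12H^2(g,p).
\]
This proves \eqref{eq:affinity}.
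\end{proof}

For a convex set $\cF$ of densities and $f_0\in\cF$, let
$\Gamma(\cF,f_0,\delta)$ be the quantity \eqref{eq:gamma} for the set
$B_\cF(f_0,\delta)$ and the seminorm $\norm\cdot_{f_0,\delta}$. It does not
increase when $\cF$ is replaced by a convex subset containing $f_0$. We call
the convex hull of finitely many densities a \emph{polytope}.

\begin{proposition}[Local Shtarkov integral]\label{prop:shtarkov}
Let $\cF$ be a convex set of densities, let $f_0\in\cF$, and let $S$ be a
nonempty countable subset of $B_\cF(f_0,\delta)$. For all integers $m\geq1$
and all $\lambda\geq1$,
\begin{equation}\label{eq:shtarkov}
 \log\int\sup_{f\in S}f^{\otimes m}\,d\mu^{\otimes m}
 \leq\frac{32}\lambda\Gamma(\cF,f_0,\delta)^2+16\lambda^2m\delta^2.
\end{equation}
\end{proposition}

\begin{proof}
By monotone convergence, it is enough to treat finite $S$. Set
$B=\operatorname{conv}(S\cup\{f_0\})-f_0$. Let $E$ be the complex span of
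$B$, with the seminorm \eqref{eq:norm}. Its members are everywhere defined
functions with integral zero. By \eqref{eq:norm-hellinger}, $B$ lies in the
unit ball.

Let $\pi$ be the measure given by Theorem~\ref{thm:poly} for $S-f_0$ and
$s=1$. For each $x\in\mathcal X^m$, apply \eqref{eq:poly} with $\tau=1$ to
the polynomial $z\mapsto\prod_{i=1}^m(f_0+z)(x_i)$. The measure $\pi$ does
not depend on $x$, so integration over $x$ gives
\[
 \int\sup_{f\in S}f^{\otimes m}\,d\mu^{\otimes m}
 \leq e^{32\Gamma(B)^2/\lambda}\int\norm{f_0+z}_1^m\,d\pi(z).
\]
On the support of $\pi$, we have $f_0+z=f+w$ with $f\in S$, $w\in E$, and
$\norm w_{f_0,\delta}\leq\lambda$. By \eqref{eq:mass},
$\norm{f_0+z}_1\leq1+16\lambda^2\delta^2$. Finally,
$\Gamma(B)\leq\Gamma(\cF,f_0,\delta)$.
\end{proof}

For the rest of this section, let $X_1,\ldots,X_n$ and $p$ be as in
Theorem~\ref{thm:local}. Almost surely $p(X_i)>0$ for all $i$. For each
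measurable $\varphi\geq0$, independence and the arithmetic--geometric mean
inequality give
\begin{equation}\label{eq:amgm}
 \E\prod_{i=1}^n\varphi(X_i)\leq\Bigl(\int\varphi\,p\,d\mu\Bigr)^n.
\end{equation}

\begin{proposition}[Exponential moment]\label{prop:moment}
Let $\cF$ be a convex model and $f_0\in\cF$. Suppose that
\begin{equation}\label{eq:critical}
 n\delta^2\geq1,\qquad\Gamma(\cF,f_0,\delta)^2\leq\kappa n\delta^2
\end{equation}
for some $\kappa\geq1$. Set $h=H(p,f_0)$ and
\[
 Z=\sup_{f\in\cF}\ \exp\{2^{-10}nH^2(f,f_0)\}
 \prod_{i=1}^n\Bigl(\frac{p+f}{2p}(X_i)\Bigr)^{1/2}.
\]
Then $\log\E Z\leq3nh^2+C\kappa^2n\delta^2$ for a universal constant $C$.
\end{proposition}

\begin{proof}
By Scheff\'e's lemma, pointwise convergence of densities implies Hellinger
convergence. So the supremum may be taken over $\cF_0$, and $Z$ is
measurable. By monotone convergence, we may assume that $\cF$ is a polytope
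containing $f_0$. Let $E$ be the complex span of $\cF-f_0$, with the
seminorm \eqref{eq:norm}. Then $B=B_\cF(f_0,\delta)-f_0$ is a compact convex
subset of its unit ball. Set
\[
 \lambda=2^{15}\kappa,\qquad v=2^{-10}n\delta^2,
\]
so that $32\Gamma(B)^2/\lambda\leq v$.

For integers $j\geq1$, define the compact sets
\[
 S_j=\{f-f_0:f\in\cF,\ (j-1)\delta^2\leq H^2(f,f_0)\leq j\delta^2\}.
\]
Convexity of $H^2$ gives $H^2(f_0+(f-f_0)/j,f_0)\leq H^2(f,f_0)/j$. Hence
$S_j\subseteq jB$. For each nonempty $S_j$, Theorem~\ref{thm:poly} supplies a
nonrandom measure $\pi_j$ with
\begin{equation}\label{eq:shell}
 \sup_{S_j}|P|^{1/2}\leq e^{jv}\int|P|^{1/2}\,d\pi_j,
 \qquad P(z)=\prod_{i=1}^n\frac{p+f_0+z}{2p}(X_i).
\end{equation}

Fix $z$ in the support of $\pi_j$. Write $z=f-f_0+w$, where $f-f_0\in S_j$,
$w\in E$, and $\norm w_{f_0,\delta}\leq\lambda$. Set $g=(p+f)/2$ and
$r=H(f,f_0)$. Convexity of $H^2$ gives $H(g,f_0)\leq h+r$. Wherever
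$f+p>0$,
\[
 |\sqrt g-\sqrt p|=\frac{|f-p|}{2(\sqrt g+\sqrt p)}
 \geq\frac14|\sqrt f-\sqrt p|.
\]
So $H^2(g,p)\geq H^2(f,p)/16\geq r^2/32-h^2/16$. Apply \eqref{eq:affinity}
to $w/2$:
\begin{align*}
 \int\sqrt{p\,|g+w/2|}\,d\mu
 &\leq1+12\lambda^2\delta^2+4\lambda\delta(h+r)-\frac{r^2}{128}+\frac{h^2}{64}\\
 &\leq1-\frac{r^2}{256}+3h^2+1038\lambda^2\delta^2.
\end{align*}
The second line uses $4\lambda\delta r\leq r^2/256+1024\lambda^2\delta^2$
and $4\lambda\delta h\leq2h^2+2\lambda^2\delta^2$. Since
$nr^2/256\geq4(j-1)v$, inequality \eqref{eq:amgm} gives
\[
 \E|P(z)|^{1/2}\leq\exp\{-4(j-1)v+3nh^2+1038\lambda^2n\delta^2\}.
\]

On the $j$th shell, the exponential factor in $Z$ is at most $e^{jv}$.
Combining this with \eqref{eq:shell} and summing over $j$, we obtain
\[
 \E Z\leq\exp\{4v+3nh^2+1038\lambda^2n\delta^2\}\sum_{j\geq1}e^{-2jv}.
\]
The sum is at most $1/(2v)\leq512$. Since $\kappa^2n\delta^2\geq1$, the
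claim follows.
\end{proof}

\begin{proposition}[Likelihood ratios and maximizers]\label{prop:mle}
Let $\cF$ be a convex model satisfying \eqref{eq:critical}. Then the
conclusions of Theorem~\ref{thm:local} hold with $\delta$ replaced by
$\kappa\delta$ and with universal constants $c$ and $C$.
\end{proposition}

\begin{proof}
Set $y=\sqrt{f_0/p}$ on $\{p>0\}$, and let
$Y=\prod_{i=1}^n\min\{4,1/y(X_i)\}$. We have
\[
 \min\{4,1/y\}\leq2-y+4(1-y)^2.
\]
For $y\geq1/4$, this follows from $1/y=2-y+(1-y)^2/y$. For $y<1/4$, the
right-hand side exceeds $4$. Since $\int yp\,d\mu=1-h^2/2$ and
$\int(1-y)^2p\,d\mu\leq h^2$, inequality \eqref{eq:amgm} gives
$\E Y\leq e^{5nh^2}$. By Proposition~\ref{prop:moment} and Markov's
inequality, with probability at least $1-e^{-t}$,
\begin{equation}\label{eq:event}
 \max\{\log Z,\log Y\}\leq C(nh^2+\kappa^2n\delta^2+t).
\end{equation}

Since $(p+f)/(2p)\geq\sqrt{f/p}$, every $f\in\cF$ satisfies
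\[
 \frac14\sum_{i=1}^n\log\frac{f(X_i)}{p(X_i)}
 \leq\log Z-2^{-10}nH^2(f,f_0).
\]
Together with \eqref{eq:event} and $H^2(f,p)\leq2H^2(f,f_0)+2h^2$, this
proves \eqref{eq:lr}.

Now let $\widehat f$ be an MLE, and let $I$ index the observations kept in
\eqref{eq:mle}. By convexity, some member of $\cF$ is positive at all of
them. So $\widehat f(X_i)>0$ for $i\in I$. Set
$\rho_i=f_0(X_i)/\widehat f(X_i)$ for $i\in I$, and $\rho_i=1$ otherwise.
The derivative of the log likelihood at $\widehat f$ in the direction
$f_0-\widehat f$ is nonpositive. Hence $\sum_{i=1}^n(1-\rho_i)\geq0$.

We claim that, for every $i$,
\begin{equation}\label{eq:pointwise}
 \log\frac{p+\widehat f}{2p}(X_i)
 \geq\log\max\{y(X_i),1/4\}+\frac{1-\rho_i}2.
\end{equation}
If $y(X_i)\leq1/4$, this follows from $-\log2\geq-\log4+1/2$. Otherwise
$f_0(X_i)>0$, so $i\in I$. The left-hand side is then at least
\[
 \frac12\log\frac{\widehat f(X_i)}{p(X_i)}
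 =\log y(X_i)-\frac12\log\rho_i
 \geq\log y(X_i)+\frac{1-\rho_i}2.
\]
This proves \eqref{eq:pointwise}. Summing over $i$ shows that
$\prod_i\frac{p+\widehat f}{2p}(X_i)\geq1/Y$. By the definition of $Z$,
\[
 2^{-10}nH^2(\widehat f,f_0)\leq\log Z+\tfrac12\log Y.
\]
Now \eqref{eq:event} and the triangle inequality give \eqref{eq:oracle}.
\end{proof}

\section{Minimax risk and likelihood risk}\label{sec:risk}

We first show that a bound on the minimax risk implies
\eqref{eq:critical}. The proof depends on the factor $1/\lambda$ in
\eqref{eq:shtarkov}.

\begin{proposition}[Entropy from risk]\label{prop:entropy}
Let $2/3<\beta<1$ and $n\delta^2\geq1$. Let $\cB$ be a convex set of
densities with $R_m(\cB)\leq\delta^2(n/m)^\beta$ for all $m\geq n$. Then
\[
 \Gamma(\cB,g,\delta)^2\leq C_\beta n\delta^2
 \qquad\text{for every }g\in\cB.
\]
\end{proposition}

\begin{proof}
Set $\alpha=2/\beta-2$, so that $0<\alpha<1$. Let $\cG\subseteq\cB$ be
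convex. Consider finite sets that lie in some ball $B_\cG(g,u)$ with
$g\in\cG$ and have pairwise Hellinger distances greater than $u/2$. Let
$D_\cG(u)$ be the supremum of the logarithms of their cardinalities. Define
\[
 Q(\cG)=1+\sup_{0<u\leq\delta}(u/\delta)^\alpha D_\cG(u).
\]

Suppose that $Q(\cG)<\infty$ and $u\leq\delta$. A maximal separated set
gives a cover of $B_\cG(g,u)$ by at most $e^{D_\cG(u)}$ balls of radius
$u/2$ with centers in $\cG$. Repeating this $l+1$ times gives a cover by at
most $\exp\{\sum_{j=0}^lD_\cG(2^{-j}u)\}$ balls of radius $2^{-l-1}u$. By
\eqref{eq:norm-hellinger}, their intersections with $B_\cG(g,u)$ have
$\norm\cdot_{g,u}$-diameter at most $2^{-l}$. In this seminorm, therefore,
\[
 1+\log N_l(B_\cG(g,u))\leq(l+1)2^{\alpha l}Q(\cG)(\delta/u)^\alpha.
\]
It follows that
\begin{equation}\label{eq:gamma-Q}
 \Gamma(\cG,g,u)^2\leq c_\alpha^2\,Q(\cG)(\delta/u)^\alpha,
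 \qquad c_\alpha=\sum_{l\geq0}\sqrt{l+1}\,2^{-(1-\alpha)l/2}.
\end{equation}
The series converges because $\alpha<1$. This is where we use $\beta>2/3$.

Now let $\cG\subseteq\cB$ be the convex hull of $k$ densities. The squared
Hellinger distance between two of its members is at most the $\ell^1$
distance between their weight vectors. A volume comparison gives
$D_\cG(u)\leq k\log(1+8/u^2)$. Since $\alpha>0$, we have $Q(\cG)<\infty$. We
next bound $Q(\cG)$ independently of $k$.

Fix $0<u\leq\delta$ and set $m=\lceil n(64\delta^2/u^2)^{1/\beta}\rceil$.
Then $m\geq n$ and
\[
 R_m(\cB)\leq u^2/64,\qquad mu^2\leq2^{10}n\delta^2(\delta/u)^\alpha.
\]
Choose an estimator $\widetilde f_m$ with risk at most $u^2/32$ on $\cB$.
Let $f_1,\ldots,f_M\in B_\cG(g,u)$ have pairwise distances greater than
$u/2$. The events $\mathcal E_j=\{H(\widetilde f_m,f_j)\leq u/4\}$ are
disjoint. By Markov's inequality, $\mathcal E_j$ has probability at least
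$1/2$ under $f_j^{\otimes m}$. Hence
\[
 \frac M2\leq\sum_{j=1}^M\int_{\mathcal E_j}f_j^{\otimes m}\,d\mu^{\otimes m}
 \leq\int\max_jf_j^{\otimes m}\,d\mu^{\otimes m}.
\]
Apply Proposition~\ref{prop:shtarkov} with center $g$, radius $u$, and
$\lambda=64c_\alpha^2$. By \eqref{eq:gamma-Q},
\[
 D_\cG(u)\leq\log2+
 \Bigl\{\tfrac12Q(\cG)+2^{14}\lambda^2n\delta^2\Bigr\}(\delta/u)^\alpha.
\]
Multiplying by $(u/\delta)^\alpha$ and taking the supremum over $u$ gives
\[
 Q(\cG)\leq2+\tfrac12Q(\cG)+2^{14}\lambda^2n\delta^2.
\]
Since $Q(\cG)$ is finite, $Q(\cG)\leq2^{16}\lambda^2n\delta^2$.

Any finite separated subset of a ball in $\cB$ lies, together with the
center, in a polytope contained in $\cB$. So $Q(\cB)$ satisfies the same
bound. Now apply \eqref{eq:gamma-Q} with $\cG=\cB$ and $u=\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Proposition~\ref{prop:mle}, it is enough to verify \eqref{eq:critical}
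with a suitable $\kappa$. Write $\Gamma=\Gamma(\cF,f_0,\delta)$, which equals
$\Gamma(\cB,f_0,\delta)$. All diameters below refer to
$\norm\cdot_{f_0,\delta}$.

In case~(a), the assumption remains true when $\beta$ is decreased. We may
thus take $\beta<1$ and apply Proposition~\ref{prop:entropy}.

In case~(b), inequality \eqref{eq:norm-hellinger} gives
$N_l(\cB)\leq N(u,\cB,H)$ for $2^{-l-2}\delta<u\leq2^{-l-1}\delta$. The
integral of $\sqrt{\delta/u}$ over this interval is
$(\sqrt2-1)2^{-l/2}\delta$. Therefore
\[
 \Gamma\leq\sum_{l\geq0}2^{-l/2}+\frac{\sqrt n\,\delta}{\sqrt2-1}
 \leq6\sqrt n\,\delta.
\]

In case~(c), fix $l\geq0$ and take $s=2^{-l-2}$. Let $V$ be an approximating
subspace of dimension $\dim(s\delta^2,\cB)$. For each $f\in\cB$, choose
$v_f\in V$ with $\norm{f-v_f}_1\leq s\delta^2$. By Lemma~\ref{lem:perturb},
\[
 \norm{f-v_f}_{f_0,\delta}\leq s/2,\qquad
 \norm{v_f-v_{f_0}}_{f_0,\delta}\leq2.
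\]
A ball of radius $2$ in $V$ is covered by at most $(1+4/s)^{\dim V}$ balls
of radius $s$. The densities $f$ for which $v_f$ lies in one such ball form
a set of diameter at most $3s\leq2^{-l}$. Hence
\[
 \log N_l(\cB)\leq n\delta^2\,2^{\alpha(l+2)}\log(17\cdot2^l).
\]
Since $\alpha<1$, summation gives $\Gamma^2\leq C_\alpha n\delta^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\overline R=\sup_{m\geq n}(m/n)^\beta R_m(\cF)$, and assume that it is
finite. Set $\delta^2=\overline R+1/n$. Condition~(a) holds at every
$f_0\in\cF$, because $R_m(\cB)\leq R_m(\cF)$. Take $p_i=f_0$ and integrate
the tail bound \eqref{eq:oracle}. If $\Delta$ is the Hellinger diameter of
$\cF$, we obtain
\begin{equation}\label{eq:almost}
 \sup_{f\in\cF}\E_{f^{\otimes n}}H^2(\widehat f_n,f)
 \leq\min\{\Delta^2,C_\beta\delta^2\}
 \leq C_\beta\bigl(\overline R+\min\{\Delta^2,1/n\}\bigr),
\end{equation}
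where we take $C_\beta\geq1$.

The Hellinger distance is continuous along segments. So there are
$f,g\in\cF$ with $H(f,g)=\frac12\min\{\Delta,n^{-1/2}\}$. They satisfy
$\operatorname{TV}(f^{\otimes n},g^{\otimes n})\leq\sqrt n\,H(f,g)\leq1/2$.
The two-point bound gives
\[
 \overline R\geq R_n(\cF)
 \geq\frac{H^2(f,g)}4\cdot
 \frac{1-\operatorname{TV}(f^{\otimes n},g^{\otimes n})}2
 \geq\frac{\min\{\Delta^2,1/n\}}{64}.
\]
Substituting this in \eqref{eq:almost} proves \eqref{eq:main}.
\end{proof}

\section{Mixture models and worst-case regret}\label{sec:applications}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
For (i), the set $\cF$ is pointwise separable because it lies in a
finite-dimensional space of functions. Condition~(c) holds at every $f_0$
with $\alpha=0$ and $\delta^2=M/n$. Choose $f_0$ so that $H^2(p,f_0)$ is
within $1/n$ of its infimum.

For (ii), choose $r,L>0$ such that the extension is holomorphic near the
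closed polydisc of radius $r$ about each point of $\Theta$, with $L^1$ norm
at most $L$ on these polydiscs. Cover $\Theta$ by $J$ cubes of side $r$
centered in $\Theta$. At each center, Cauchy's estimate bounds the $L^1$
norm of the Taylor coefficient of multi-index $\nu$ by $Lr^{-|\nu|}$. Keep
the terms with $\nu\in\{0,\ldots,j-1\}^d$. On the corresponding cube, the
$L^1$ error is at most $Ld2^{d-j}$. Assign each $\theta$ to the first cube
that contains it and integrate against $G$. Every mixture is then within
$Ld2^{d-j}$ of a fixed space of dimension at most $Jj^d$. Thus, for
$0<s\leq1$ and $n\geq2$,
\[
 \dim(s/n,\cF)\leq C'\{1+\log(n/s)\}^d\leq C''(\log n)^ds^{-1/2},
\]
where the constants depend only on the kernel and $\Theta$. Take $C''$ large
enough that $C''(\log2)^d\geq1$. Condition~(c) holds with $\alpha=1/2$ and
$\delta^2=C''(\log n)^d/n$.

For the last claim in (ii), let $\mu$ be the uniform law on
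$\Theta=[0,2\pi]^d$, and take the Poisson kernel
$k_\theta(x)=\sum_{\ell\in\mathbb Z^d}2^{-\norm\ell_1}
e^{i\ell\cdot(x-\theta)}$. For large $n$, let $j$ be the largest integer
with $j^d2^{dj}\leq\sqrt n/2$. Then $j\asymp\log n$. For signs
$\sigma_\ell$ indexed by $\{1,\ldots,j\}^d$, the function
$1+n^{-1/2}\sum_\ell\sigma_\ell2^{\norm\ell_1}\cos(\ell\cdot\theta)$ is a
mixing density. Its mixture is
$1+n^{-1/2}\sum_\ell\sigma_\ell\cos(\ell\cdot x)$, which takes values in
$[1/2,3/2]$. The squared Hellinger distance between two such mixtures is
comparable to $1/n$ times the Hamming distance between their signs.
Assouad's lemma \citep[Theorem~2.12]{Tsybakov2009} gives
$R_n(\cF)\geq cj^d/n$.

For (iii), expand the kernel in probabilists' Hermite polynomials:
\[
 k_\theta/k_0=\sum_\nu\theta^\nu\,\mathrm{He}_\nu/\nu!
 \qquad\text{in }L^2(k_0).
\]
For an integer $j\geq6r^2$, the terms with $|\nu|>j$ have squared norm
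\[
 \sum_{i>j}\frac{\norm\theta_2^{2i}}{i!}
 \leq\sum_{i>j}\Bigl(\frac{er^2}i\Bigr)^i\leq2^{-j}.
\]
Cauchy--Schwarz and integration against $G$ give
$\dim(2^{-j/2},\cF)\leq\binom{j+d}d$. For $0<s\leq1$, take
$j=q+\lceil2\log_2(1/s)\rceil$. Then $2^{-j/2}\leq s/n$. Since $q\geq6d$,
\[
 \binom{j+d}d=\binom{q+d}d\prod_{i=q+1}^j\Bigl(1+\frac di\Bigr)
 \leq\binom{q+d}d\Bigl(\frac76\Bigr)^{j-q}
 \leq2\binom{q+d}ds^{-1/2}.
\]
So condition~(c) holds with $\alpha=1/2$ and $\delta^2=2\binom{q+d}d/n$.
\end{proof}

The last argument also gives the bound of \citet[Theorem~1.1]{WL2026} for
the unconstrained Gaussian NPMLE. By translation, let the true mixing law
$G$ be centered, with coordinatewise sub-Gaussian parameter $\sigma$. Take
$r=C_{d,\sigma}\sqrt{\log n}$ so that $G\{\norm\theta_2>r\}\leq1/n$ and the
sample lies in the ball of radius $r$ with probability at least $1-1/n$. On
that event, every unconstrained maximizer is supported in the ball
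\citep[Lemma~4.2]{WL2026}, so it is an MLE for the model in part~(iii). Let
$f_0$ be the mixture with $G$ conditioned on the ball. Then
$H^2(p,f_0)\leq2/n$, and \eqref{eq:oracle} bounds the risk by
$C_{d,\sigma}(\log n)^d/n$.

For the regret, we use the standard inequality
\begin{equation}\label{eq:risk-redundancy}
 R_m(\cF)\leq\Red_m(\cF)/m
\end{equation}
\citep[see][]{YB1999}. To obtain it, take a density $Q$ on $\mathcal X^m$
and estimate $f$ by the average of the $m$ conditional densities
$Q(\,\cdot\mid X_1,\ldots,X_{i-1})$. Convexity, the bound
$H^2\leq\mathrm{KL}$, and the chain rule show that the risk is at most
$\mathrm{KL}(f^{\otimes m}\Vert Q)/m$.

\begin{proof}[Proof of Corollary~\ref{cor:regret}]
Let $T=1+\sup_{m\geq n}(n/m)^\gamma\Red_m(\cF)$, and assume that it is
finite. Set $\delta^2=16T/n$. By \eqref{eq:risk-redundancy},
Proposition~\ref{prop:entropy} applies to $\cF$ with $\beta=1-\gamma$. So
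$\Gamma(\cF,g,\delta)^2\leq C_\gamma T$ for every $g\in\cF$.

Again by \eqref{eq:risk-redundancy}, some estimator based on $n$
observations has maximal risk at most $T/n$. Given $M$ members of $\cF$ with
pairwise distances greater than $\delta$, the member nearest to this
estimator is the true one with probability at least $3/4$. Under the uniform
prior, the mutual information between the index and the sample is at most
$\Red_n(\cF)$. Fano's inequality gives
$\frac34\log M\leq\Red_n(\cF)+\log2\leq T$.

Thus at most $e^{4T/3}$ balls $B_\cF(g,\delta)$ cover $\cF$. The supremum in
the definition of $\Reg_n$ may be taken over $\cF_0$. Apply
Proposition~\ref{prop:shtarkov} with $m=n$ and $\lambda=1$ to the part of
$\cF_0$ in each ball, and add the integrals. This gives
$\Reg_n(\cF)\leq C_\gamma T$. The claims about the model in
Theorem~\ref{thm:sharp} are proved in Appendix~\ref{sec:sharp}.
\end{proof}

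\begin{appendix}
\section{Inconsistency at the critical rate}\label{sec:sharp}

We prove Theorem~\ref{thm:sharp}. The model is built from a ball in the Haar
version of the Besov space $B^1_{1,\infty}$. This ball has small $L^2$
entropy, but it can fit any finite set of points.

Let $\mathcal D_l$ be the set of half-open dyadic intervals of length
$2^{-l}$ in $[0,1)$. For a dyadic interval $I$, let $\psi_I$ equal $1$ on
its left half, $-1$ on its right half, and $0$ elsewhere. Write
$\psi=\psi_{[0,1)}$. These functions are orthogonal, have integral zero, and
satisfy $\norm{\psi_I}_2^2=|I|$. Let $\mathcal W$ be the set of finite sums
$w=\sum_{l\geq1}\sum_{I\in\mathcal D_l}c_I\psi_I$ such that
\[
 \sup_x|w(x)|\leq1,\qquad
 \sum_{I\in\mathcal D_l}|c_I|\leq1\quad\text{for every }l\geq1.
\]
Define
\[
 \cF=\Bigl\{1+\theta\Bigl(\frac\psi8+\frac w4\Bigr):
 0\leq\theta\leq1,\ w\in\mathcal W\Bigr\}.
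\]
This is the convex hull of $f_0=1$ and the convex set
$1+\psi/8+\mathcal W/4$. Its members are densities with values in
$[5/8,11/8]$. It lies in a countable union of finite-dimensional spaces of
bounded functions, so it is separable under uniform convergence. Hence it is
a convex model. On $\cF$, both $H^2$ and $\mathrm{KL}$ are comparable to the
squared $L^2$ distance.

We first find the maximizers. Almost surely, $X_1,\ldots,X_n$ are distinct.
Choose disjoint dyadic intervals $I_i\ni X_i$ with distinct lengths, all at
most $1/2$. The function $w=\sum_i\psi_{I_i}(X_i)\psi_{I_i}$ belongs to
$\mathcal W$ and equals $1$ at each observation. For fixed $\theta$, the
maximum of the likelihood over $\mathcal W$ is therefore attained and equals
\[
 \prod_{i=1}^n\Bigl\{1+\theta\Bigl(\frac{\psi(X_i)}8+\frac14\Bigr)\Bigr\}.
\]
This is strictly increasing in $\theta$. So an MLE exists, and every MLE has
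$\theta=1$. Orthogonality gives
\[
 \frac18=\int_0^1(\widehat f_n-f_0)\psi\,dx
 \leq\lVert\widehat f_n-f_0\rVert_1\leq2H(\widehat f_n,f_0).
\]
The maximal likelihood is at least $(9/8)^n$, so also
$\Reg_n(\cF)\geq n\log(9/8)$.

We next bound the entropy. Fix an integer $L\geq1$ and set
$K_l=2^{L+(L-l)/2}$. Given $w\in\mathcal W$, round each coefficient at level
$l$ toward zero to a multiple of $1/K_l$. Call the result $\widetilde w$.
Each rounding error is at most $\min\{|c_I|,1/K_l\}$. The squared errors at
level $l$ therefore sum to at most $\min\{2^l/K_l^2,1/K_l\}$, and
\[
 \norm{w-\widetilde w}_2^2
 \leq\sum_{l\leq L}K_l^{-2}+\sum_{l>L}2^{-l}K_l^{-1}\leq C4^{-L}.
\]
After multiplication by $K_l$, the rounded coefficients at level $l$ form an
integer vector with $2^l$ entries and $\ell^1$ norm at most
$\lfloor K_l\rfloor$. Separating positive and negative parts shows that
there are at most $\binom{2^{l+1}+\lfloor K_l\rfloor}{\lfloor K_l\rfloor}$
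such vectors. This number is $1$ when $K_l<1$. For integers
$1\leq a\leq b$, we have $\log\binom{a+b}a\leq a\{1+\log(1+b/a)\}$. Since
$K_l/2^l=2^{3(L-l)/2}$, the logarithm of the count at level $l$ is at most
\[
 C\,2^L\,2^{-|L-l|/2}(1+|L-l|).
\]
The sum over $l$ is at most $C2^L$. Rounding $\theta$ to a multiple of
$2^{-L}$ as well, we partition $\cF$ into at most $\exp(C2^L)$ sets of $L^2$
diameter at most $C2^{-L}$. In particular, $\log N(u,\cF,H)=O(1/u)$.

Choose one density from each set, and let $Q$ be the uniform mixture of
their $n$-fold products. Then
$\mathrm{KL}(f^{\otimes n}\Vert Q)\leq C2^L+Cn4^{-L}$ for every $f\in\cF$.
Let $L$ be the least positive integer with $8^L\geq n$. We obtain
$\Red_n(\cF)\leq Cn^{1/3}$, and \eqref{eq:risk-redundancy} gives
$R_n(\cF)\leq Cn^{-2/3}$.

For the lower bound, keep this $L$ and consider
\[
 f_\sigma=1+\frac\psi8+2^{-L-2}\sum_{I\in\mathcal D_L}\sigma_I\psi_I,
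 \qquad\sigma\in\{-1,1\}^{\mathcal D_L}.
\]
These densities belong to $\cF$. The squared $L^2$ distance between two of
them is $8^{-L}/4$ times the Hamming distance between their signs. Since
$n8^{-L}\leq1$, Assouad's lemma gives
$R_n(\cF)\geq c\,2^L8^{-L}\geq c'n^{-2/3}$. This completes the proof.
\end{appendix}

\section*{Statement on AI use}
This article, including its proofs, was written by Claude (Anthropic).

\end{document}
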